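\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hf}{\mathcal H_f}
\newcommand{\Htr}{\mathcal H_{\rm tr}}
\newcommand{\LO}{\mathsf O}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\minrk}{minrk}
\DeclareMathOperator{\tr}{tr}

\title{A $p$-adic Haemers bound on the Shannon capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach an upper bound on the Shannon capacity of graphs to every field with a non-archimedean absolute value. Each of these bounds lies in the asymptotic spectrum of graphs. Trivial absolute values give the fractional Haemers bounds, so the family is never worse than the fractional-cover minrank bound of Hu, Tamo and Shayevitz. The $p$-adic absolute values give new bounds.

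On explicit $N$-vertex graphs a $2$-adic bound is at most $N^{0.82}$, while the fractional Haemers bounds over all fields, every upper bound on the entanglement-assisted capacity, and Vrana's interpolations between such bounds are all at least $N^{1-\varepsilon}$. Against the Lov\'asz number, the fractional Haemers bounds and Li's trace-norm bound, the gap is almost exponential: $\exp(C(\log\log N)^2)$ versus $N^{1-\varepsilon}$. In particular, the previously known spectral points do not determine the Shannon capacity.
\end{abstract}

\section{Introduction}

Graphs are finite, simple and nonempty. The Shannon capacity of $G$ is $\Theta(G)=\sup_n\alpha(G^{\boxtimes n})^{1/n}$, where $\boxtimes$ is the strong product. A block matrix $M=(M_{xy})_{x,y\in V(G)}$ with square diagonal blocks \emph{fits} $G$ if every $M_{xx}$ is nonzero and $M_{xy}=0$ for all distinct non-adjacent $x,y$. Blocks of size $1\times1$ are allowed.

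\subsection{The best previous bounds}

The classical upper bounds on $\Theta$ are the Lov\'asz number $\vartheta$ \cite{Lov} and Haemers' bound $\minrk_\F$ \cite{Hae}, the least rank of a fitting matrix over $\F$ with $1\times1$ blocks. For a graph parameter $g$, Hu, Tamo and Shayevitz \cite{HTS} defined
\[
g^*(G)=\min\Bigl\{\sum_{\emptyset\ne S\subseteq V(G)} w(S)\,g(G[S]) \ :\ w\ge0,\ \sum_{S\ni x}w(S)\ge1\text{ for all }x\Bigr\}.
\]
A feasible $w$ is called a fractional cover. Their main theorem says that $\Theta\le g^*$ whenever $g\ge\alpha$ is submultiplicative. They showed that $\minrk_\F^*$ can be smaller than both $\vartheta$ and Haemers' bound over every field.

The stronger bounds now known are best described using Zuiddam's asymptotic spectrum \cite{Zui}. Write $G\le H$ if some map $V(G)\to V(H)$ sends distinct non-adjacent pairs to distinct non-adjacent pairs. A \emph{spectral point} is a graph parameter that is monotone under $\le$, additive under disjoint union, multiplicative under $\boxtimes$, and equal to $1$ on $K_1$. Every spectral point is at least $\Theta$, and Zuiddam proved that $\Theta$ is their pointwise minimum. To my knowledge, the state of the art is as follows.

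\begin{enumerate}
\item The fractional Haemers bound of Blasiak \cite{Bla} and Bukh and Cox \cite{BC} is
\begin{equation}\label{eq:Hf}
\Hf^\F(G)=\inf\Bigl\{\frac{\rank M}{\min_x\rank M_{xx}}: M\text{ over }\F\text{ fits }G\Bigr\}
\end{equation}
(this form is from \cite[Section 2.1]{BC}). It is a spectral point, and $\Hf^\F\le\minrk^*_\F$. The tracial Haemers bound $\Htr$ of Gao, Gribling and Li \cite{GGL} is a spectral point with $\Htr\le\Hf^{\mathbb C}$.

\item The Lov\'asz number is a spectral point. So are the fractional clique cover number, the projective rank of the complement, and the R\'enyi points of Mghirbi and Douglas \cite{MD}. All of these are at least $\vartheta$.

\item Li \cite{Li} recently found a spectral point $\LO$, defined using the trace norm, that can be smaller than $\vartheta$. He also defined Schatten-norm versions $\LO_s$ for $1\le s<\infty$. Like $\vartheta$ \cite{Bei}, all of them are upper bounds on the entanglement-assisted capacity $\Theta_*\ge\Theta$. The parameter $\Theta_*$ is itself the pointwise minimum of a set of spectral points \cite{LZ}.

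\item Vrana \cite[Theorems 1.1 and 1.2]{Vra} showed that each spectral point $f$ has an isomorphism-invariant refinement $f(G,P)$, where $P$ is a probability distribution on $V(G)$. It is log-concave in $P$, and $f(G)=\max_Pf(G,P)$. For finitely many spectral points $f_i$ and weights $\lambda_i\ge0$ with sum $1$, the \emph{interpolant}
\[
G\longmapsto\max_P\prod_i f_i(G,P)^{\lambda_i}
\]
is again a spectral point. It can be smaller than every $f_i(G)$.
\end{enumerate}

To compare with all these bounds at once, define two sets of spectral points:
\begin{align*}
\Gamma&=\{\Hf^\F:\F\text{ any field}\}\cup\{\Htr\}\cup\{\text{spectral points }f\ge\Theta_*\},\\
\Gamma_0&=\{\Hf^\F:\F\text{ any field}\}\cup\{\Htr,\LO\}\cup\{\text{spectral points }f\ge\vartheta\}\subseteq\Gamma .
\end{align*}
Let $U(G)$ be the infimum of $f(G)$ over all interpolants $f$ of members of $\Gamma$. Define $U_0(G)$ in the same way from $\Gamma_0$. Then $\Theta\le U\le U_0$, and \emph{every bound listed above is at least $U$}. Geometric means, pointwise limits and passage to strong powers preserve the property of being at least $U$. By Lemma~\ref{lem:combine} below, so does the operation $g\mapsto g^*$ when it is evaluated on a vertex-transitive graph. The same closure statements hold for $U_0$.

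\subsection{New results}

A \emph{valued field} is a field $K$ with a map $|\cdot|_K:K\to[0,\infty)$ that vanishes exactly at $0$ and satisfies
\[
|ab|_K=|a|_K|b|_K,\qquad |a+b|_K\le\max(|a|_K,|b|_K).
\]
For a matrix $M$ over $K$, let $\|M\|$ be the largest absolute value of an entry, and put
\[
s_j(M)=\inf\{\|M-X\|:\rank X<j\},\qquad \nu(M)=\sum_{j\ge1}s_j(M).
\]
Thus $\nu(M)$ is the sum of the non-archimedean singular values of $M$. Our bound is
\[
\Psi_K(G)=\inf\Bigl\{\frac{\nu(M)}{\min_x\nu(M_{xx})}: M\text{ over }K\text{ fits }G\Bigr\}.
\]
For a prime $p$ and $0<u<1$, write $\Psi_{p,u}$ for the case $K=\Q$, $|a|_K=u^{v_p(a)}$, where $v_p$ is the $p$-adic valuation.

\begin{theorem}\label{thm:main}
For every valued field $K$, the parameter $\Psi_K$ is a spectral point. For every graph $G$ and every field $\F$,
\[
\Theta(G)\le\inf_K\Psi_K(G)\le\Hf^\F(G)\le\minrk^*_\F(G).
\]
\end{theorem}

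The simplest case needs only a Smith normal form. Let $B$ be an integer matrix with $1\times1$ blocks that fits $G$. Suppose that $v_p(B_{xx})\le\delta$ for all $x$, and let $b_1,b_2,\dots$ be the nonzero invariant factors of $B$. Then
\[
\Theta(G)\le\inf_{0<u<1}\ \sum_i u^{\,v_p(b_i)-\delta}.
\]
The limit $u\to1$ is the rank of $B$ over $\Q$. If $\delta=0$, the limit $u\to0$ is its rank over $\F_p$. The next theorem shows that intermediate values of $u$ can beat all the previous bounds simultaneously.

\begin{theorem}\label{thm:all}
For every $\varepsilon>0$ there is $u_0>0$ with the following property. For each fixed $u\in(0,u_0]$ there are explicit Cayley graphs $G$, with arbitrarily large order $N$, such that
\[
\Theta(G)\le\Psi_{2,u}(G)\le N^{0.82}\qquad\text{and}\qquad U(G)\ge N^{1-\varepsilon}.
\]
\end{theorem}

Hence $\Theta\ne U$, and for small $u$ the point $\Psi_{2,u}$ is not a limit of interpolants of the known spectral points. Against $U_0$ the gap is much larger.

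\begin{theorem}\label{thm:exp}
For every prime $p$ and every $\varepsilon>0$ there are a constant $C$ and explicit Cayley graphs $G$, with arbitrarily large order $N$, such that
\[
\Theta(G)\le\inf_u\Psi_{p,u}(G)\le\exp\bigl(C(\log\log N)^2\bigr)\qquad\text{and}\qquad U_0(G)\ge N^{1-\varepsilon}.
\]
Moreover, $\Psi_K(G)\ge N^{1-\varepsilon}$ whenever $|p|_K\in\{0,1\}$. So no prime can be left out of the new family.
\end{theorem}

For a concrete instance, join two words of length $15$ over a $Q$-letter alphabet when their Hamming distance is even and different from $8$. Then $U_0$ is at least a constant times $Q^8$, whereas we prove $\Theta\le e^2(15Q)^5$ (Example~\ref{ex}).

The idea is that one $p$-adic absolute value can use two kinds of low-rank structure. An integer matrix of low rank modulo $p$ has small $\nu$ if $u$ is small. A matrix of low rank over $\Q$, with a moderate power of $p$ in its denominators, has small $\nu$ if $u$ is not too small. In our graphs, each kind of matrix accounts for some of the non-edges.

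The definition of $\Psi_K$ is modelled on \eqref{eq:Hf}, and it can be seen as a non-archimedean counterpart of Li's $\LO$. The proof of multiplicativity follows Bukh and Cox \cite{BC}. The examples use the polynomial method of Frankl and Wilson \cite{FW}, and obtain lower bounds from the complement as in \cite{Alo,BC}.

\section{Facts about spectral points}

Let $f$ be a spectral point. Adding edges to a graph cannot increase $f$. For graphs on a common set of $N$ vertices, let $G_1\cap G_2$ be the graph of their common edges. Then
\begin{align}
f(G_1\cap G_2)&\le f(G_1)f(G_2),\label{eq:cap}\\
f(G)&\ge N/f(\ol G).\label{eq:compl}
\end{align}
Indeed, the map $x\mapsto(x,x)$ shows that $G_1\cap G_2\le G_1\boxtimes G_2$, and \eqref{eq:compl} is the case $G_1=G$, $G_2=\ol G$.

The next lemma uses a standard random covering argument; compare \cite[Lemma 3.1]{Vra}.

\begin{lemma}\label{lem:combine}
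\emph{(a)} Every spectral point $f$ satisfies $f^*=f$.

\emph{(b)} Let $G$ be vertex-transitive. Then $U(G)=\inf_{f\in\Gamma}f(G)$, and $g^*(G)\ge U(G)$ for every graph parameter $g\ge U$. The same holds for $U_0$ and $\Gamma_0$.
\end{lemma}

\begin{proof}
Let $N=|V(G)|$.

(a) Clearly $1\le f^*(G)\le f(G)$. Let $w$ be an optimal fractional cover, and put $L=n\ln N$. Select each product $S_1\times\dots\times S_n$ independently with probability $\min(1,L\prod_iw(S_i))$. A vertex of $G^{\boxtimes n}$ is left uncovered with probability at most $e^{-L}=N^{-n}$. Add a singleton for each uncovered vertex.

In the preorder $\le$, the graph $G^{\boxtimes n}$ is at most the disjoint union of the subgraphs induced by the resulting sets. Applying $f$ and taking expectations gives $f(G)^n\le Lf^*(G)^n+1$. Take $n$th roots and let $n\to\infty$.

(b) By log-concavity and averaging over automorphisms, the uniform distribution maximizes each $f_i(G,P)$. So an interpolant has value $\prod_if_i(G)^{\lambda_i}\ge\min_if_i(G)$ at $G$. This proves the first claim.

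For nonempty $S\subseteq V(G)$, the images of $S$ under automorphisms support a fractional cover of total weight $N/|S|$. By (a), every spectral point satisfies $f(G[S])\ge |S|f(G)/N$. Hence $g(G[S])\ge U(G[S])\ge|S|U(G)/N$. Every fractional cover satisfies $\sum_Sw(S)|S|\ge N$, so $g^*(G)\ge U(G)$. The proof for $U_0$ is identical.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Fix a valued field $K$. The set $R=\{a:|a|_K\le1\}$ is a subring, and $\|AB\|\le\|A\|\|B\|$ for matrices over $K$. We include proofs of the standard properties of $\nu$ that we need.

\begin{lemma}\label{lem:nu}
For matrices over $K$ the following hold.
\begin{enumerate}
\item[(a)] $\|M\|\le\nu(M)\le\|M\|\rank M$.
\item[(b)] $\nu(AMB)\le\nu(M)$ if $A$ and $B$ have entries in $R$. In particular, deleting, permuting or repeating rows and columns does not increase $\nu$.
\item[(c)] If $M=ADB$, where $A,B$ are invertible over $R$ and $D$ is a rectangular diagonal matrix with diagonal entries $d_i$, then $\nu(M)=\sum_i|d_i|_K$. Every $M$ has such a factorization.
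\item[(d)] $\nu(M\oplus M')=\nu(M)+\nu(M')$ and $\nu(M\otimes M')=\nu(M)\nu(M')$.
\item[(e)] $\nu(M+M')\le\nu(M)+\nu(M')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $s_j(M)\le s_1(M)=\|M\|$, and $s_j(M)=0$ for $j>\rank M$.

(b) If $\rank X<j$, then $\rank(AXB)<j$ and $\|AMB-AXB\|\le\|M-X\|$.

(c) Perform Gaussian elimination on rows and columns, always choosing a remaining entry of largest absolute value as the pivot. All multipliers lie in $R$, so this gives a factorization. For any such factorization, (b) gives $\nu(M)=\nu(D)$.

Order the entries so that $|d_1|_K\ge|d_2|_K\ge\cdots$. Keeping only the first $j-1$ of them shows that $s_j(D)\le|d_j|_K$. Conversely, suppose that $\|D-X\|<|d_j|_K$. The leading $j\times j$ submatrix of $X$ is then $\operatorname{diag}(d_1,\dots,d_j)(I+E)$ with $\|E\|<1$. Since $|\det(I+E)-1|_K<1$, this submatrix is nonsingular, and $\rank X\ge j$. Thus $s_j(D)=|d_j|_K$.

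(d) Take the direct sum or the tensor product of the factorizations in (c).

(e) Apply (b) and (d) to $M+M'=\begin{pmatrix}I&I\end{pmatrix}(M\oplus M')\begin{pmatrix}I\\ I\end{pmatrix}$.
\end{proof}

For a fitting matrix $M$, write $\mu(M)=\min_x\nu(M_{xx})>0$. Clearly $\Psi_K(K_1)=1$. We check the other three axioms.

\paragraph{Monotonicity.} Let $\varphi$ witness $G\le H$, and let $M$ fit $H$. Then $M'=(M_{\varphi(x)\varphi(y)})_{x,y}$ fits $G$. We have $\mu(M')\ge\mu(M)$, and $\nu(M')\le\nu(M)$ by Lemma~\ref{lem:nu}(b).

\paragraph{Additivity.} A matrix fitting $G\sqcup H$ has the form $M=M_1\oplus M_2$, where $M_1$ fits $G$ and $M_2$ fits $H$. Therefore
\[
\nu(M)\ge\Psi_K(G)\mu(M_1)+\Psi_K(H)\mu(M_2)\ge\bigl(\Psi_K(G)+\Psi_K(H)\bigr)\mu(M).
\]
Conversely, given such $M_1$ and $M_2$, the matrix $(M_1\otimes I_a)\oplus(M_2\otimes I_b)$ fits $G\sqcup H$. Its ratio is
\[
\frac{a\nu(M_1)+b\nu(M_2)}{\min(a\mu(M_1),\,b\mu(M_2))}.
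\]
As $a/b\to\mu(M_2)/\mu(M_1)$, this tends to $\nu(M_1)/\mu(M_1)+\nu(M_2)/\mu(M_2)$.

\paragraph{Multiplicativity.} If $M_1$ fits $G$ and $M_2$ fits $H$, then $M_1\otimes M_2$ fits $G\boxtimes H$. Both $\nu$ and $\mu$ multiply, by Lemma~\ref{lem:nu}(d). So $\Psi_K(G\boxtimes H)\le\Psi_K(G)\Psi_K(H)$.

Conversely, let $M$ fit $G\boxtimes H$. Group its blocks by their first coordinate into larger blocks $M^{xx'}$, for $x,x'\in V(G)$. Each $M^{xx}$ fits $H$, so $\nu(M^{xx})\ge\Psi_K(H)\mu(M)$. With the larger blocks, $M$ fits $G$. Hence
\[
\nu(M)\ge\Psi_K(G)\min_x\nu(M^{xx})\ge\Psi_K(G)\Psi_K(H)\mu(M).
\]

Thus $\Psi_K$ is a spectral point, and $\alpha(G^{\boxtimes n})\le\Psi_K(G^{\boxtimes n})=\Psi_K(G)^n$. Give a field $\F$ the trivial absolute value, which is $1$ on all nonzero elements. Then $\nu=\rank$ by Lemma~\ref{lem:nu}(c), so $\Psi_\F=\Hf^\F$. Finally, Lemma~\ref{lem:combine}(a) gives $\Hf^\F=(\Hf^\F)^*\le\minrk_\F^*$. \qed

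\section{Matrices that depend on Hamming distance}\label{sec:ham}

Let $\Sigma$ be an abelian group of order $Q\ge2$, let $k\ge1$, and put
\[
N=Q^k,\qquad W=kQ.
\]
For $x,y\in\Sigma^k$, let $d(x,y)$ be their Hamming distance, and let $j(x,y)=k-d(x,y)$. Define integer matrices $A_0,\dots,A_k$ by
\[
A_i(x,y)=\binom{j(x,y)}{i}=\sum_{S\subseteq[k],\,|S|=i}\mathbf 1[x_S=y_S].
\]
Each summand is a direct sum of $Q^i$ all-ones matrices. So $A_i$ is positive semidefinite over $\mathbb R$, and over every field
\begin{equation}\label{eq:rankA}
\rank A_i\le\binom kiQ^i\le\frac{W^i}{i!},\qquad \sum_{i\le m}\rank A_i\le eW^m .
\end{equation}
For $g:\Z\to\Q$, put $\Delta g(j)=g(j+1)-g(j)$. Newton's interpolation formula gives
\begin{equation}\label{eq:newton}
\bigl(g(j(x,y))\bigr)_{x,y}=\sum_{i=0}^ka_iA_i,\qquad a_i=\Delta^ig(0).
\end{equation}
Let $D_r$ be the Cayley graph on $\Sigma^k$ in which distinct $x,y$ are adjacent when $r$ divides $d(x,y)$.

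\begin{lemma}\label{lem:ham}
Let $r,q>1$ be powers of the prime $p$, and put $\ell=\lfloor k/q\rfloor$.
\begin{enumerate}
\item[(a)] If $h\in\Q[z]$ has degree at most $m$, then the matrix $(h(d(x,y)))$ has rank at most $eW^m$ over $\Q$.
\item[(b)] If $K$ has characteristic $p$, then $\Psi_K(D_q)\le eW^{q-1}$.
\item[(c)] If $u=W^{-r}$, then $\Psi_{p,u}(D_r)\le eW^{r-1}$.
\item[(d)] For every $u\in(0,1)$, we have $\Psi_{p,u}(\ol{D_q})\le eW^\ell\,u^{-v_p(q^\ell\ell!)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In \eqref{eq:newton} with $g(j)=h(k-j)$, we have $a_i=0$ for $i>m$. Apply \eqref{eq:rankA}.

For (b) and (c), let $B_r=(\mathbf 1[r\mid d(x,y)])$. This matrix fits $D_r$ and has unit diagonal. It has the form \eqref{eq:newton} with $g$ integer-valued and $r$-periodic. Let $T$ be the shift operator, so that $\Delta=T-1$. As $r$ is a power of $p$, we have $(T-1)^r=T^r-1+p\,\pi(T)$ for some $\pi\in\Z[T]$. Hence $\Delta^r=p\,\pi(T)$ on $r$-periodic functions, and
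\begin{equation}\label{eq:div}
p^{\lfloor i/r\rfloor}\text{ divides }a_i.
\end{equation}
This is a weak form of the Fleck--Weisman congruence \cite{Wei}.

(b) Apply \eqref{eq:div} to $B_q$. Over $K$, only the terms with $i<q$ survive. So $\nu(B_q)\le\rank_KB_q\le eW^{q-1}$.

(c) By \eqref{eq:div}, $|a_i|_K\le W^{-r\lfloor i/r\rfloor}\le W^{r-1-i}$. Lemma~\ref{lem:nu}(a),(e) and \eqref{eq:rankA} give
\[
\nu(B_r)\le\sum_i|a_i|_K\rank A_i\le\sum_iW^{r-1-i}\,\frac{W^i}{i!}\le eW^{r-1}.
\]

(d) The integer matrix with entries $\prod_{t=1}^\ell(tq-d(x,y))$ fits $\ol{D_q}$. Its diagonal entries are $q^\ell\ell!$. By (a) and Lemma~\ref{lem:nu}(a), its value of $\nu$ is at most $eW^\ell$.
\end{proof}

\section{Proof of Theorem~\ref{thm:all}}

We recall the definition of $\Theta_*$; see \cite{CLMW} and \cite[Section II]{Li}. An entanglement-assisted code for $G$ consists of a density matrix $\rho$ and positive semidefinite matrices $\rho_i^x$, indexed by messages $i$ and vertices $x$. They must satisfy $\sum_x\rho_i^x=\rho$ for each $i$, and $\rho_i^x\rho_j^y=0$ whenever $i\ne j$ and $x,y$ are equal or adjacent. The largest possible number of messages is $\alpha_*(G)$, and $\Theta_*(G)=\sup_n\alpha_*(G^{\boxtimes n})^{1/n}$. Tensoring codes shows that $\alpha_*$ is supermultiplicative. Deleting edges cannot decrease it.

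Our first ingredient is a Hadamard graph. Bri\"et, Buhrman and Gijswijt \cite{BBG} used graphs of this kind to separate $\Theta$ from $\Theta_*$. Let $n=2^\sigma$ with $\sigma\ge2$, and index the coordinates of $\F_2^n$ by $\F_2^\sigma$. Let $V$ be the group of vectors of even weight whose coordinate at $0$ vanishes, so $|V|=2^{n-2}$. Let $\Omega$ be the graph on $V$ that joins vectors at Hamming distance $n/2$. The vectors $z_x=((-1)^{x_i})_i\in\Z^n$ satisfy
\begin{equation}\label{eq:orth}
z_x\cdot z_x=n,\qquad z_x\cdot z_y=0\quad\text{if $x,y$ are adjacent in }\Omega.
\end{equation}
Let $\gamma=2-\frac34\log_23<0.812$ be the binary entropy of $1/4$.

\begin{lemma}\label{lem:had}
We have $\alpha_*(\Omega)\ge|V|/n$. If $u\le1/|V|$, then $\Psi_{2,u}(\Omega)\le2^{\gamma n}$.
\end{lemma}

\begin{proof}
The first claim uses the protocol of \cite{CLMW}. The linear functionals on $\F_2^\sigma$ form a subgroup of $V$ of order $n$, and each of its cosets is a clique of $\Omega$. By \eqref{eq:orth}, each coset gives an orthogonal basis of $\mathbb R^n$. Take the cosets as messages and put $\rho=I/n$. Let $\rho_i^x=z_xz_x^{\mathsf T}/n^2$ if $x$ lies in coset $i$, and let $\rho_i^x=0$ otherwise. This is a code with $|V|/n$ messages.

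The second claim uses a polynomial of Frankl--Wilson type, as in \cite{IT}. Put $c=n/4$. The distance between $x,y\in V$ is $2h$ for an integer $h=h(x,y)$ with $0\le h<2c$. Define an integer matrix by
\[
B_{xy}=\binom{h(x,y)-1}{c-1}.
\]
Its diagonal entries are $\pm1$. For $1\le h<2c$, Lucas' theorem shows that $\binom{h-1}{c-1}$ is odd exactly when $h=c$. So if $A$ is the adjacency matrix of $\Omega$, then $I+A=B+2E$ for an integer matrix $E$.

Each row of $B$ is a polynomial of degree at most $c-1$ in $y\in\{0,1\}^n$. Hence $\rank_\Q B\le\sum_{i<c}\binom ni$. Since $I+A$ fits $\Omega$, Lemma~\ref{lem:nu} gives
\[
\Psi_{2,u}(\Omega)\le\nu(B)+\nu(2E)\le\sum_{i<c}\binom ni+u|V|\le\sum_{i\le n/4}\binom ni\le2^{\gamma n}.\qedhere
\]
\end{proof}

\paragraph{The graphs.} Fix $n=2^\sigma$ and a power of two $q$, both large enough that
\[
\frac{\gamma n}{n-2}+\frac1q<0.82,\qquad\frac{\sigma}{n-2}<\varepsilon,\qquad\frac1q<\varepsilon .
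\]
Put $u_0=1/|V|$ and fix $u\in(0,u_0]$. In Section~\ref{sec:ham}, take $k=q^2$ and $\Sigma=V^t$, where $t\to\infty$. On $\Sigma^k=V^{kt}$ define the Cayley graph
\[
G=\Omega^{\boxtimes kt}\cap\ol{D_q}.
\]
Here $D_q$ refers to Hamming distance over the alphabet $\Sigma$. We have $N=2^{(n-2)kt}$ and $W^q=N^{1/q+o(1)}$.

\paragraph{Upper bound.} By \eqref{eq:cap}, Lemma~\ref{lem:had} and Lemma~\ref{lem:ham}(d) with $\ell=q$,
\[
\Psi_{2,u}(G)\le2^{\gamma nkt}\cdot eW^qu^{-v_2(q^qq!)}=N^{\gamma n/(n-2)+1/q+o(1)}.
\]
This is at most $N^{0.82}$ for large $t$.

\paragraph{Lower bound.} By Lemma~\ref{lem:combine}(b), it suffices to bound each member of $\Gamma$ from below. The estimates below do not depend on the member chosen.

Suppose that $\F$ has characteristic $2$. The graph $\ol G$ contains $D_q$, so \eqref{eq:compl} and Lemma~\ref{lem:ham}(b) give $\Hf^\F(G)\ge N/(eW^{q-1})$. This is at least $N^{1-\varepsilon}$ for large $t$.

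Suppose that $\F$ has any other characteristic. By \eqref{eq:orth}, the Gram matrix of the vectors $z_{x_1}\otimes\dots\otimes z_{x_{kt}}$ vanishes on the edges of $G$. Its diagonal entries are powers of $2$, so it fits $\ol G$ over $\F$. Hence
\[
\Hf^\F(\ol G)\le n^{kt}=N^{\sigma/(n-2)}\le N^\varepsilon .
\]
The same bound holds for $\Htr(\ol G)\le\Hf^{\mathbb C}(\ol G)$. By \eqref{eq:compl}, both parameters are at least $N^{1-\varepsilon}$ on $G$.

Finally, every $f\ge\Theta_*$ satisfies
\[
f(G)\ge\alpha_*(G)\ge\alpha_*(\Omega)^{kt}\ge N/n^{kt}\ge N^{1-\varepsilon}.
\]
Therefore $U(G)\ge N^{1-\varepsilon}$ for large $t$. \qed

\section{Proof of Theorem~\ref{thm:exp}}

Keep the notation of Section~\ref{sec:ham}. Let $1<r<q$ be powers of $p$, and set
\[
G=D_r\cap\ol{D_q},\qquad m=\lfloor k/r\rfloor .
\]
Two words are adjacent in $G$ when their distance is divisible by $r$ but not by $q$.

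\begin{proposition}\label{prop:lower}
Put $\Lambda=4(6k)^kW^{\max(m,\,q-1)}$. Then $U_0(G)\ge N/\Lambda$. Also, $\Psi_K(G)\ge N/\Lambda$ whenever $|p|_K\in\{0,1\}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:combine}(b), it suffices to treat the stated $\Psi_K$, which include every $\Hf^\F$, together with $\Htr$, $\LO$ and $\vartheta$. In Steps 1--3 we show that the parameter is at most $\Lambda$ on $\ol G$, which suffices by \eqref{eq:compl}.

\medskip\noindent\emph{Step 1: $|p|_K=0$.} Here $K$ has characteristic $p$. Since $\ol G$ contains $D_q$, Lemma~\ref{lem:ham}(b) gives $\Psi_K(\ol G)\le eW^{q-1}$.

\medskip\noindent\emph{Step 2: $|p|_K=1$, and the tracial bound.} Define a rational symmetric matrix by
\[
F_{xy}=\prod_{t=1}^m\Bigl(1-\frac{d(x,y)}{tr}\Bigr)=(-1)^m\binom{d(x,y)/r-1}{m}.
\]
It has unit diagonal and vanishes on the edges of $G$, so it fits $\ol G$. By Lemma~\ref{lem:ham}(a), $\rank_\Q F\le eW^m$.

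The entries of $F$ lie in $\Z[1/p]$. Indeed, for each prime $p'\ne p$, the number $d(x,y)/r-1$ is a $p'$-adic integer, and by continuity the polynomial $\binom zm$ maps $p'$-adic integers to $p'$-adic integers.

Since $|p|_K=1$, the ring $\Z[1/p]$ maps into $R$. The image of $F$ fits $\ol G$ and has unit diagonal. Its rank is at most $eW^m$, because vanishing minors still vanish. So $\Psi_K(\ol G)\le eW^m$. In particular, $\Htr(\ol G)\le\Hf^{\mathbb C}(\ol G)\le eW^m$.

\medskip\noindent\emph{Step 3: Li's bound.} In Steps 3 and 4, absolute values are the usual real ones. Li \cite[Proposition 9]{Li} proved that if a Hermitian matrix $F$ with unit diagonal fits a graph $H$, then
\[
\LO(H)\le\rank(F)\cdot\max_x|F|_{xx},\qquad\text{where }|F|=(F^2)^{1/2}.
\]
We apply this to $H=\ol G$ and the matrix of Step 2.

The number $z=d(x,y)/r$ lies in $[h,h+1]$ for some integer $0\le h\le m$. Therefore $\prod_{t=1}^m|t-z|\le h!\,(m-h)!\le m!$, so all entries of $F$ lie in $[-1,1]$. In the expansion $F=\sum_ia_iA_i$ from \eqref{eq:newton}, it follows that $|a_i|\le2^i$.

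The matrix $F$ commutes with the translations of $\Sigma^k$, so $|F|$ has constant diagonal. Each $A_i$ is positive semidefinite with trace $N\binom ki$. The triangle inequality for the trace norm now gives
\[
|F|_{xx}=\frac{\tr|F|}{N}\le\sum_i2^i\binom ki=3^k .
\]
Hence $\LO(\ol G)\le e\,3^kW^m\le\Lambda$.

\medskip\noindent\emph{Step 4: the Lov\'asz number.} Related estimates for Johnson graphs appear in \cite{Lin}; we need explicit dependence on $k$. By \cite[Theorem 4]{Lov}, if a positive semidefinite matrix $X$ has unit diagonal and vanishes on the edges of $G$, then $\vartheta(G)\ge N^{-1}\sum_{x,y}X_{xy}$.

Call an integer $s\in[0,k]$ \emph{bad} if it is a positive multiple of $r$, and \emph{good} otherwise. Put
\[
\eta_s=(3k)^{-s}(Q-1)^{-\lfloor s/r\rfloor},\qquad
\xi_s=\begin{cases}\eta_s&\text{if $s$ is good},\\0&\text{if $s$ is bad},\end{cases}
\qquad X_{xy}=\xi_{d(x,y)} .
\]
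Then $X$ has unit diagonal and vanishes on the edges of $G$. The characters of $\Sigma^k$ form a basis of eigenvectors. A character $\chi$ with exactly $i$ trivial components satisfies
\[
\sum_{x}\chi(x)z^{d(0,x)}=(1+(Q-1)z)^i(1-z)^{k-i}.
\]
Its eigenvalue is therefore
\[
\lambda_i=\sum_{s=0}^i\binom is(Q-1)^s\tau_s,\qquad\text{where }\tau_s=\sum_{t=0}^{k-i}(-1)^t\binom{k-i}{t}\xi_{s+t}.
\]
Since $0\le\xi_{s+t}\le(3k)^{-t}\eta_s$, we have $|\tau_s-\xi_s|\le\eta_s\sum_{t\ge1}3^{-t}=\eta_s/2$. Write $w_s=\binom is(Q-1)^s\eta_s$ for $0\le s\le i$. Then
\[
\lambda_i\ge\frac12\Bigl(\sum_{s\text{ good}}w_s-\sum_{s\text{ bad}}w_s\Bigr).
\]
If $s\le i$ is bad, then $s-1$ is good and
\[
\frac{w_s}{w_{s-1}}=\frac{i-s+1}{s}\cdot\frac1{3k}\le\frac13 .
\]
So the bad terms make up at most a quarter of $\sum_sw_s$. It follows that $\lambda_i\ge\frac14\sum_sw_s\ge w_i/4>0$, and $X$ is positive definite. Its row sums equal $\lambda_k$. Using $Q-1\ge Q/2$, we get
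\[
\vartheta(G)\ge\lambda_k\ge\frac{(Q-1)^{k-m}}{4(3k)^k}\ge\frac{N}{4(6k)^kQ^m}\ge\frac N\Lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Fix a power $r>1$ of $p$ with $3/r\le\varepsilon$. Let $b\to\infty$, and take
\[
q=p^b,\qquad k=rq,\qquad Q=k^r .
\]
Then $N=k^{rk}$, $W=k^{r+1}$, $m=q$ and $\lfloor k/q\rfloor=r$. For large $b$,
\[
\Lambda=4\cdot6^kk^{(2+1/r)k}\le k^{3k}=N^{3/r}\le N^\varepsilon .
\]
Proposition~\ref{prop:lower} now gives both lower bounds.

For the upper bound, take $u=W^{-r}$. We have $v_p(q^rr!)\le r(b+1)$. By \eqref{eq:cap} and Lemma~\ref{lem:ham}(c),(d),
\[
\Psi_{p,u}(G)\le eW^{r-1}\cdot eW^{r}\,W^{r^2(b+1)}.
\]
Here $r$ is fixed, $\log W=(r+1)\log k$, $b\le\log_2k$ and $k\le\log N$. So the logarithm of the right-hand side is at most $C(\log\log N)^2$, where $C$ depends only on $r$.
\end{proof}

\begin{example}\label{ex}
Take $p=r=2$, $q=8$ and $k=15$. Proposition~\ref{prop:lower} gives $U_0(G)\ge cQ^8$ for an absolute constant $c>0$.

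The matrix $B_2$ corresponds to $g(j)=(1-(-1)^j)/2$, so $a_0=0$ and $a_i=(-2)^{i-1}$ for $i\ge1$. With $u=1/W$ this gives
\[
\Psi_{2,u}(D_2)\le\sum_{i\ge1}W^{1-i}\,\frac{W^i}{i!}\le eW.
\]
Lemma~\ref{lem:ham}(d) gives $\Psi_{2,u}(\ol{D_8})\le eW^4$. By \eqref{eq:cap}, $\Theta(G)\le e^2(15Q)^5$.
\end{example}

\section{Open questions}

Theorem~\ref{thm:exp} makes no claim about $\Theta_*$ or about $\LO_s$ for $s>1$. These are covered by Theorem~\ref{thm:all}, whose exponent $0.82$ comes from the Hadamard graph. Can that exponent be replaced by $\varepsilon$? Also, our examples are large. We do not know whether some $\Psi_K$ improves the known upper bound for a small graph, such as the complement of the Schl\"afli graph.

\end{document}
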